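\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}\hspace{1ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Heat Kernels on Non-abelian Covers]{Long Time Asymptotics of Heat Kernels on Non-abelian Covers: Expansions and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat kernel on a regular cover of a compact Riemannian manifold, under mixed Dirichlet and Neumann boundary conditions. For every deck group of polynomial growth we prove a long time expansion to all orders, with a Gaussian remainder that is uniform in both space variables. No other infinite deck group gives a power law correction to the decay on the base. We then show that exact asymptotics need not exist at all: Davies' ratio limit conjecture fails on a regular cover of a closed surface of genus four.
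\end{abstract}
\maketitle

\section{Introduction.}

Let $\hat H$ be the heat kernel of a regular cover of a compact Riemannian manifold $M$, under mixed boundary conditions. For abelian deck groups of rank $k$, Geng and Iyer~\cite{GI} proved that
\begin{equation}\label{e:GI}
\hat H(t,x,y)\sim C(x,y)\,t^{-k/2}e^{-\lambda_0t}\qquad\text{as }t\to\infty,
\end{equation}
where $\lambda_0$ is the principal eigenvalue of $M$. They also found the Gaussian profile in $x,y$, and left non-abelian covers open. Two questions arise.
\begin{enumerate}
\item Which covers obey a law of the form~\eqref{e:GI}, and how accurately?
\item Does every regular cover satisfy $\hat H(t,x,y)\sim C(x,y)r(t)$ for some positive functions $C$ and $r$?
\end{enumerate}
Theorem~\ref{t:exp} and Proposition~\ref{p:general} answer the first. Theorem~\ref{t:counter} answers the second in the negative.

\subsection{Covers of Polynomial Growth.}
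Abelian covers of closed manifolds were treated through Floquet theory by Lott~\cite{Lott} and Kotani and Sunada~\cite{KS}, the latter with a full expansion. Mu\~noz-Thon~\cite{MT} recently gave expansions that can be differentiated, in the region $d(x,y)=O(\sqrt t)$.

For random walks on groups and covering graphs of polynomial growth, the leading term is due to Alexopoulos~\cite{Al} and Ishiwata~\cite{Is}, and Namba~\cite{Na} obtained integrated Edgeworth expansions. The closest result to ours is that of Katsuda~\cite[Theorem~1.3]{Ka}. It is an expansion in powers of $t^{-1/2}$, at fixed points $x,y$, on torsion free nilpotent covers of closed manifolds. It does not cover moving points, and the vanishing of the odd orders is conditional there.

Theorem~\ref{t:exp} allows any deck group of polynomial growth and mixed boundary conditions. It holds uniformly in $x$ and $y$, with a Gaussian remainder, and it shows that the odd orders always vanish at fixed points. We use no representation theory. We start from the two-scale ansatz of homogenization~\cite{BLP}, whose first terms were used on nilpotent groups in~\cite{Al,Is}. Matching its initial data to high order would be difficult. We avoid this by raising the error to a high power.

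\subsection{General Covers and Davies' Conjecture.}
Davies~\cite{Da} conjectured that on any complete manifold $\hat H(t,x,y)/\hat H(t,z,z)$ has a positive limit. Question~(2) is this conjecture for covers. Ledrappier and Lim~\cite{LL} proved it for universal covers of closed negatively curved manifolds. Kozma~\cite{Ko} disproved it for graphs and outlined a version for manifolds, and Li~\cite{Li} recently disproved it for a warped cylinder. In these examples two different ends take turns in dominating the heat kernel, so the space is far from periodic. To our knowledge the case of covers of compact manifolds was open.

Our counterexample keeps Kozma's idea of alternation, but places it inside the deck group, which is a free product $G_1*G_2$. Cartwright~\cite{Ca} discovered that a random walk on a free product can inherit its asymptotics from the factors; see also~\cite{CG}. We tune a metric so that the heat kernel inherits from both factors at once. The factors have oscillating spectra, and are built from diagonal products in the spirit of~\cite{KP,BZ}.

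\subsection{What Remains Open.}
We do not decide question~(2) for universal covers, since our deck group is not constructed to be finitely presented. For amenable groups of superpolynomial growth we find $C(x,y)$ but give no formula for $r(t)$.

\para{Plan of this paper.}
Sections~\ref{s:poly} and~\ref{s:general} contain the statements for covers of polynomial growth and for general covers. The corresponding proofs occupy Sections~\ref{s:pfexp} and~\ref{s:pfgeneral}.

\section{Long Time Behaviour on Covers of Polynomial Growth.}\label{s:poly}

Let $M$ be compact and connected, with smooth and possibly empty boundary. Let $\hat M$ be a connected regular cover with infinite deck group $G$ and distance $d$. Functions on quotients of $\hat M$ are identified with their lifts, and $x,y$ denote interior points.

Fix a closed set $\partial_DM\subseteq\partial M$. We impose Dirichlet conditions over $\partial_DM$ and Neumann conditions elsewhere. That is, on each cover the form domain is the $H^1$-closure of the compactly supported smooth functions vanishing near the preimage of $\partial_DM$. Let $\lambda_0$ and $\phi_0>0$ be the principal eigenvalue and eigenfunction of $-\Delta$ on $M$, with $\|\phi_0\|_{L^2(M)}=1$. Put $\theta=\phi_0$ if $\partial_DM$ is a union of components of $\partial M$, and $\theta=1$ otherwise.

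By Gromov's theorem~\cite{Gr}, a group of polynomial growth has a torsion free nilpotent subgroup $\Gamma$ of finite index. Let $\fn$ be the Lie algebra of its Malcev completion $N$.

\begin{theorem}\label{t:exp}
Suppose $G$ has polynomial growth of degree $D$, and let $\delta_\eps$, $|\xi|$, $\xi_{x,y}$ and $h$ be as defined below. There are functions $a_j(x,y,\xi)$ on $\hat M\times\hat M\times\fn$ such that for every $n\ge1$, all $t\ge4$ and all $x,y$,
\begin{multline}\label{e:main}
\Big|t^{D/2}e^{\lambda_0t}\hat H(t,x,y)-\sum_{j=0}^{n-1}t^{-j/2}a_j\big(x,y,\delta_{t^{-1/2}}\xi_{x,y}\big)\Big|\\
\le C_n\,\theta(x)\theta(y)\,t^{-n/2}\exp\Big(-\frac{d(x,y)^2}{C_nt}\Big).
\end{multline}
The leading coefficient is
\[
a_0(x,y,\xi)=\frac{\phi_0(x)\phi_0(y)}{[G:\Gamma]}\,h_1(\xi).
\]
Each $a_j$ is $\Gamma$-periodic in $x$ and in $y$, is smooth in $\xi$, and satisfies $a_j(x,y,\delta_{-1}\xi)=(-1)^ja_j(x,y,\xi)$. Each $\xi$-derivative of $a_j$ is at most $C\theta(x)\theta(y)e^{-c|\xi|^2}$ in absolute value, for some $C,c>0$.
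\end{theorem}

We now give the definitions. Identify $N$ with $\fn$ by the exponential map, and normalize Lebesgue measure so that $\Gamma$ has covolume one. Write $\fn=\mathfrak v_1\oplus\dots\oplus\mathfrak v_r$, where $\mathfrak v_i\oplus\dots\oplus\mathfrak v_r$ is the $i$-th term of the lower central series. Then $D=\sum i\dim\mathfrak v_i$. For $\eps\in\R$ let $\delta_\eps$ act on $\mathfrak v_i$ as multiplication by $\eps^i$, and let $|\xi|=\max_i\|\xi_i\|^{1/i}$. The group laws
\[
\xi*_\eps\xi'=\delta_\eps\big(\delta_\eps^{-1}\xi\cdot\delta_\eps^{-1}\xi'\big)
\]
are polynomial in $(\eps,\xi,\xi')$, by the Campbell--Hausdorff formula. At $\eps=0$ they give a stratified group $N_0$. Choose a basis $(X_a)$ of $\fn$ adapted to the decomposition, in which $X_1,\dots,X_k$ span $\mathfrak v_1$. We also write $X_a$ for the left invariant field on $N$, and $X_a^0$ for the one on $N_0$.

Since $N$ is contractible, there is a smooth $\Gamma$-equivariant map $\Phi\colon\hat M\to N$. We choose it with vanishing normal derivative on $\partial\hat M$, which can be arranged by collapsing a collar. Set
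\[
\xi_{x,y}=\Phi(y)^{-1}\Phi(x),\qquad \Phi^{-1}d\Phi=\sum_a\omega^aX_a .
\]
By Guivarc'h's estimate for the word metric~\cite{Gu}, $1+|\xi_{x,y}|\asymp1+d(x,y)$.

The $\omega^a$ are tangential $1$-forms on $M_1=\hat M/\Gamma$. On $M_1$ put $L_0=-\Delta-\lambda_0$ and $\phi=[G:\Gamma]^{-1/2}\phi_0$. The operators
\[
T_ab=2\omega^a\cdot\nabla b+b\operatorname{div}\omega^a
\]
are antisymmetric on $H^1(M_1)$, so $\ip{T_a\phi,\phi}=0$. Hence $L_0g_a=T_a\phi$ has a unique solution $g_a\perp\phi$. Define
\begin{equation}\label{e:A}
A_{ac}=\int_{M_1}\phi^2\,\omega^a\cdot\omega^c-\ip{L_0g_a,g_c},\qquad 1\le a,c\le k .
\end{equation}
This matrix is positive definite (Section~\ref{s:approx}). Finally, $h_t$ is the heat kernel on $N_0$ of the sub-Laplacian $\mathcal L=\sum_{a,c\le k}A_{ac}X_a^0X_c^0$.

\begin{remark}[Abelian covers]
If $G$ is abelian, take $\Gamma\cong\Z^k$ complementary to the torsion subgroup, and obtain $\Phi$ by integrating tangential harmonic forms. Then $8\pi^2A$ is the form $\mathcal I$ of~\cite{GI}, and
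\[
h_1(\xi)=(4\pi)^{-k/2}(\det A)^{-1/2}e^{-A^{-1}\xi\cdot\xi/4}.
\]
So the case $n=1$ contains the main theorem of~\cite{GI}, with the error $o(1)$ improved to $O(\theta(x)\theta(y)t^{-1/2}e^{-d(x,y)^2/Ct})$.
\end{remark}

\begin{remark}[Fixed points]
The function $\eps\mapsto\eps^ja_j(x,y,\delta_\eps\xi_{x,y})$ is smooth and even. Thus for fixed $x,y$ only integer powers occur:
\[
\hat H(t,x,y)\sim t^{-D/2}e^{-\lambda_0t}\Big(\frac{h_1(0)\phi_0(x)\phi_0(y)}{[G:\Gamma]}+\frac{c_1(x,y)}t+\frac{c_2(x,y)}{t^2}+\cdots\Big).
\]
\end{remark}

\section{Long Time Behaviour on General Covers.}\label{s:general}

The next result says that polynomial growth is necessary for a law like~\eqref{e:GI}, and that the spatial profile survives on every amenable cover. Its two parts transfer to our setting theorems on random walks due to Varopoulos~\cite{VSC} and Avez~\cite{Av}.

\begin{proposition}\label{p:general}
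Fix $x,y,z$ in the interior of $\hat M$.
\begin{enumerate}
\item If $G$ does not have polynomial growth, then $t^ae^{\lambda_0t}\hat H(t,x,y)\to0$ for every $a$.
\item If $G$ is amenable, then $\hat H(t,x,y)/\hat H(t,z,z)\to\phi_0(x)\phi_0(y)/\phi_0(z)^2$.
\end{enumerate}
\end{proposition}

Without amenability there may be no profile at all.

\begin{theorem}\label{t:counter}
There are a smooth metric on the closed orientable surface of genus four, a regular cover $\hat M$ of this surface, and points $x,y\in\hat M$, such that
\[
\liminf_{t\to\infty}\frac{\hat H(t,x,x)}{\hat H(t,y,y)}<\limsup_{t\to\infty}\frac{\hat H(t,x,x)}{\hat H(t,y,y)} .
\]
In particular, there are no positive functions $C$ and $r$ with $\hat H(t,\cdot,\cdot)\sim C(\cdot,\cdot)\,r(t)$.
\end{theorem}

\begin{remark}[Higher dimensions]
Heat kernels multiply under products. Taking the product with a compact manifold therefore gives counterexamples in every dimension at least three, with or without boundary.
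\end{remark}

\section{Proof of Theorem~\ref{t:exp}.}\label{s:pfexp}

We construct a family of operators that solves the heat equation to high order, but is only known to be within $O(t^{-1/4})$ of the heat semigroup. The family belongs to a class that is stable under composition, and this lets us improve the error.

\para{Plan of this section.}
Section~\ref{s:prelim} collects estimates valid on any cover, and Section~\ref{s:class} introduces the class of kernels. Section~\ref{s:pfmain} deduces the theorem from two lemmas, which are proved in Sections~\ref{s:approx} and~\ref{s:first}.

\subsection{Preliminary Estimates.}\label{s:prelim}
Here $G$ is arbitrary. On $\hat M$ let $L=-\Delta-\lambda_0$, with quadratic form $Q$. Let $E_t=e^{-tL}$, whose kernel is $p_t=e^{\lambda_0t}\hat H(t,\cdot,\cdot)$. We use the standard ground state inequality
\begin{equation}\label{e:gs}
\int\phi_0^2\,|\nabla(u/\phi_0)|^2\le Q(u).
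\end{equation}
It holds on every cover of $M$, with equality when $u/\phi_0$ is smooth and compactly supported. In particular $L\ge0$. We also have
\begin{equation}\label{e:time1}
p_1(x,z)\le C\theta(x)e^{-cd(x,z)^2},\qquad \int p_1(x,z)\phi_0(z)\,dz=\phi_0(x).
\end{equation}
For $\theta=1$ the bound follows by comparison with the Neumann kernel, since $\hat M$ has bounded geometry. For $\theta=\phi_0$ one adds the parabolic gradient estimate at the Dirichlet boundary and Hopf's lemma. The identity follows by summing over the deck group.

Since $L\ge0$, the Davies--Gaffney estimate gives $|\ip{E_tu,v}|\le e^{-r^2/4t}\|u\|\|v\|$ when the supports of $u,v$ are at distance $r$. Write
\begin{equation}\label{e:sandwich}
p_t(x,y)=\ip{E_{t-2}\,p_1(y,\cdot),\,p_1(x,\cdot)}
\end{equation}
and split $p_1(x,\cdot)$ and $p_1(y,\cdot)$ at distance $d(x,y)/3$ from their poles. This gives
\begin{equation}\label{e:gauss}
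p_t(x,y)\le C\theta(x)\theta(y)e^{-cd(x,y)^2/t},\qquad t\ge4 .
\end{equation}

Given a finite generating set $\mathcal S$ of $G$, let
\[
\cD(f)=\sum_{\gamma\in G}\sum_{\beta\in\mathcal S}|f(\gamma\beta)-f(\gamma)|^2 .
\]
Then $\|f(\,\cdot\,\beta)-f\|_{\ell^2}\le|\beta|_{\mathcal S}\,\cD(f)^{1/2}$ for all $\beta\in G$, where $|\beta|_{\mathcal S}$ is the word length. Fix a small closed ball $O$ in the interior of $\hat M$, and let $Ru(\gamma)$ be the mean of $u/\phi_0$ over $\gamma O$. Fix a smooth, equivariant, compactly supported partition of unity $(\chi_\gamma)$, and let $If=\phi_0\sum_\gamma f(\gamma)\chi_\gamma$. Both $R\colon L^2(\hat M)\to\ell^2(G)$ and $I\colon\ell^2(G)\to L^2(\hat M)$ are bounded.

\begin{lemma}[Discretization]\label{l:disc}
We have
\[
Q(If)\le C\cD(f)\qquad\text{and}\qquad\cD(Ru)+\|u-IRu\|^2\le CQ(u).
\]
\end{lemma}
\begin{proof}
The first bound follows from the equality case of~\eqref{e:gs}. Let $\hat M'$ be $\hat M$ minus the lift of a thin collar of $\partial M$. If the collar is thin enough, the integral of $v^2$ over its lift is at most $\|v\|_{H^1}^2/(2+2\lambda_0)$. Hence
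\[
\|v\|^2\le2\int_{\hat M'}v^2+Q(v).
\]
The set $\hat M'$ is connected, and $\phi_0\ge c>0$ on it. The Poincar\'e inequality on the translates of a large bounded connected subdomain, together with~\eqref{e:gs}, gives
\[
\cD(Ru)+\int_{\hat M'}|u-IRu|^2\le C\int_{\hat M'}|\nabla(u/\phi_0)|^2\le CQ(u).
\]
Now take $v=u-IRu$, for which $Q(v)\le CQ(u)$.
\end{proof}

\subsection{A Class of Kernels.}\label{s:class}
For the rest of this section we replace $M$ by $M_1$. Thus $G=\Gamma$ and $\phi=\phi_0$. We write $\eps=t^{-1/2}$. For each law $*_\eps$ the inverse of $\xi$ is $-\xi$, and locally uniformly in $\eps$,
\begin{equation}\label{e:tri}
|\xi*_\eps\xi'|\le C(1+|\xi|+|\xi'|).
\end{equation}
Say that a differential operator $P$ on $\fn$ with polynomial coefficients has \emph{weight} $w$ if $P(f\circ\delta_\eps)=\eps^w(Pf)\circ\delta_\eps$. Since $*_\eps$ is polynomial in $\eps$, the left or right invariant field on $N$ generated by an element of $\mathfrak v_i$ is a finite sum of operators of weights at least $i$. For $X_a\in\mathfrak v_i$, the part of weight $i$ is $X_a^0$.

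Let $\cG$ be the space of smooth functions on $\fn$ each of whose derivatives is $O(e^{-c|\xi|^2})$ for some $c>0$. The Gaussian estimates for $h$ and its derivatives~\cite[Chapter~IV]{VSC} say that $h_1\in\cG$. Also $h_1(-\xi)=h_1(\delta_{-1}\xi)=h_1(\xi)$.

A \emph{symbol} is a smooth function $\kappa(\eps,\xi)$ on $\R\times\fn$ with two properties. Each of its derivatives is $O(e^{-c|\xi|^2})$, locally uniformly in $\eps$, and $\kappa(-\eps,\delta_{-1}\xi)=\kappa(\eps,\xi)$. A family of operators $K(t)$ on $L^2(\hat M)$ is \emph{admissible} if its kernel is a finite sum
\begin{equation}\label{e:adm}
\sum b(x)\,b'(y)\,\eps^D\kappa(\eps,\delta_\eps\xi_{x,y}),\qquad b,b'\in L^2(M),
\end{equation}
in which the $\kappa$ are symbols. It has \emph{type} $a>0$ if
\[
\sum b\otimes b'\otimes\kappa(0,\cdot)=\phi_0\otimes\phi_0\otimes h_a .
\]
If $K(t)$ is admissible of type $a$, then so is $K(t)^*$, and $K(a't)$ is admissible of type $aa'$.

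Cut $\hat M$ into translates of a bounded fundamental domain $U$. Young's inequality on $\Gamma$ shows that, for bounded $\eps$, a kernel dominated by
\begin{equation}\label{e:dom}
|b(x)b'(y)|\,\eps^De^{-c|\delta_\eps\xi_{x,y}|^2}
\end{equation}
has operator norm at most $C\|b\|\|b'\|$. In particular, admissible families are bounded for $t\ge1$.

\begin{lemma}[Composition]\label{l:comp}
Let $K$ and $K'$ be admissible of types $a$ and $a'$. Then $K(t)K'(t)$ agrees with an admissible family of type $a+a'$, up to an operator of norm $O(t^{-n})$ for every $n$.
\end{lemma}
\begin{proof}
Let $\mathcal Y=\sum_aX_a^2$, summed over the whole basis. This operator is elliptic on the compact manifold $\Gamma\backslash N$, so $\mathcal Y^n$ has a bounded Green function when $2n>\dim N$. Applying this to the periodization of $f\in\cG$ gives
\begin{equation}\label{e:poisson}
\sup_{w\in N}\Big|\sum_{\gamma\in\Gamma}f(\gamma w)-\int_Nf\Big|\le C_n\|\mathcal Y^nf\|_{L^1(N)} .
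\end{equation}
The composition of two terms of the form~\eqref{e:adm} has kernel
\[
b(x)b'''(y)\int_Ub'(z)b''(z)\sum_\gamma f(\gamma\Phi(z))\,dz,
\]
where
\[
f(w)=\eps^{2D}\kappa\big(\eps,\delta_\eps(w^{-1}\Phi(x))\big)\,\kappa'\big(\eps,\delta_\eps(\Phi(y)^{-1}w)\big).
\]
A left invariant field in $w$ acts as a right invariant field on the first factor and as a left invariant field on the second. In either case it gains a factor $\eps$. By~\eqref{e:tri},
\[
\|\mathcal Y^nf\|_{L^1}\le C\eps^{2n+D}e^{-c|\delta_\eps\xi_{x,y}|^2}.
\]
By~\eqref{e:poisson} and~\eqref{e:dom}, we may therefore replace the sum over $\gamma$ by $\int f$, at a cost $O(t^{-n})$ in norm. Finally, $\int f=\eps^D\kappa''(\eps,\delta_\eps\xi_{x,y})$, where
\[
\kappa''(\eps,\xi)=\int\kappa(\eps,(-v)*_\eps\xi)\,\kappa'(\eps,v)\,dv .
\]
This is a symbol, by~\eqref{e:tri} and the identity $\delta_{-1}\xi*_{-\eps}\delta_{-1}\xi'=\delta_{-1}(\xi*_\eps\xi')$. At $\eps=0$ it is a convolution on $N_0$. Since $\|\phi_0\|=1$ and $h$ is a convolution semigroup, the types add.
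\end{proof}

\subsection{Proof of the Expansion (Theorem~\ref{t:exp}).}\label{s:pfmain}

\begin{lemma}[Approximate solutions]\label{l:approx}
For every $n\ge1$ there is an admissible family $K$ of type $1$ such that
\begin{equation}\label{e:approx}
\|K(t')-E_{t'-t}K(t)\|\le Ct^{-n}\qquad\text{for }1\le t\le t' .
\end{equation}
\end{lemma}

\begin{lemma}[First order accuracy]\label{l:first}
Any such family satisfies $\|E_t-K(t)\|\le Ct^{-1/4}$ for $t\ge4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
\emph{Step 1: improving the error.} Fix $n>D$, take $K$ from Lemma~\ref{l:approx}, and let $m=4n$. By Lemma~\ref{l:first},
\[
\big\|\big(E_{2t}-K(t)K(t)^*\big)^m\big\|\le Ct^{-n}.
\]
Expand the power. One term is $E_{2mt}$. In each of the others, every maximal string $E_{2jt}$ has a factor $K(t)$ immediately to its right or a factor $K(t)^*$ immediately to its left. By~\eqref{e:approx} and its adjoint, we can absorb the string into that factor, which becomes $K((2j+1)t)$ or its adjoint. The cost is $O(t^{-n})$.

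By Lemma~\ref{l:comp}, each of these terms is thus, up to its sign and an error $O(t^{-n})$, admissible of type $2m$. The signs add up to $-1$. After rescaling time, we obtain an admissible family $\tilde K$ of type $1$ with
\begin{equation}\label{e:opnorm}
\|E_t-\tilde K(t)\|\le Ct^{-n},\qquad t\ge1 .
\end{equation}

\emph{Step 2: pointwise bounds.} By~\eqref{e:time1}, replacing $E_{t-2}$ by $\tilde K(t-2)$ in~\eqref{e:sandwich} costs at most $C\theta(x)\theta(y)t^{-n}$. Write $\tilde K$ as in~\eqref{e:adm}, and put
\[
\eps'=(t-2)^{-1/2}=\eps(1-2\eps^2)^{-1/2}.
\]
Since $\xi_{z,w}=\xi_{y,w}\xi_{x,y}\xi_{z,x}$ in $N$, the new expression equals $\eps^D\mathcal K(\eps,x,y,\delta_\eps\xi_{x,y})$, where
\begin{multline*}
\mathcal K(\eps,x,y,\xi)=(\eps'/\eps)^D\sum\iint p_1(x,z)b(z)\,p_1(y,w)b'(w)\\
\times\kappa\big(\eps',\,\delta_{\eps'}\xi_{y,w}*_{\eps'}\delta_{\eps'/\eps}\xi*_{\eps'}\delta_{\eps'}\xi_{z,x}\big)\,dz\,dw .
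\end{multline*}
This function is smooth in $(\eps,\xi)$ for $|\eps|\le1/2$. It is $\Gamma$-periodic in $x$ and in $y$, and is unchanged by $(\eps,\xi)\mapsto(-\eps,\delta_{-1}\xi)$. By~\eqref{e:time1} and~\eqref{e:tri}, each of its $(\eps,\xi)$-derivatives is $O(\theta(x)\theta(y)e^{-c|\xi|^2})$. The identity in~\eqref{e:time1} gives
\[
\mathcal K(0,x,y,\xi)=\phi_0(x)\phi_0(y)h_1(\xi).
\]

\emph{Step 3: the remainder.} By~\eqref{e:gauss} and the bounds on $\mathcal K$, the difference $p_t-\eps^D\mathcal K$ is also $O(\theta(x)\theta(y)e^{-cd(x,y)^2/t})$. The geometric mean of our two bounds gives
\[
\big|t^{D/2}p_t(x,y)-\mathcal K(\eps,x,y,\delta_\eps\xi_{x,y})\big|\le C\theta(x)\theta(y)\,t^{-(n-D)/2}e^{-cd(x,y)^2/2t}.
\]
Expand $\mathcal K$ in its first argument by Taylor's theorem, and set $a_j=\partial_\eps^j\mathcal K|_{\eps=0}/j!$. This proves~\eqref{e:main} with $n-D$ terms, along with the stated properties of the $a_j$.

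It remains to see that the $a_j$ with $j<n-D$ do not change when $n$ increases. For fixed $x,y$, every point of $\fn$ is a limit, as $\eps\to0$, of points $\delta_\eps\xi_{\gamma x,y}$ with $\gamma\in\Gamma$. By continuity in $\xi$, the expansion therefore determines $a_0,a_1,\dots$ in turn.
\end{proof}

\subsection{Approximate Solutions (Proof of Lemma~\ref{l:approx}).}\label{s:approx}

We first check that $A$ is positive definite. For $z\in\R^k$ let $\omega=\sum z_a\omega^a$ and $g=\sum z_ag_a$. Integration by parts gives
\[
\int_M\omega\cdot(\phi_0\nabla g-g\nabla\phi_0)=-\ip{L_0g,g}.
\]
Together with~\eqref{e:gs} on $M$, this yields $\int_M\phi_0^2|\omega+d(g/\phi_0)|^2\le Az\cdot z$. If $Az\cdot z=0$, then $\omega$ has no periods. But $\omega$ is the differential of a linear function of the $\mathfrak v_1$-component of $\Phi$, and the $\mathfrak v_1$-components of $\Gamma$ span $\mathfrak v_1$. Hence $z=0$.

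For $m\ge0$ let $\cG_m$ consist of the functions $t^{-(D+m)/2}\kappa(\delta_{t^{-1/2}}\xi)$, where $\kappa\in\cG$ satisfies $\kappa\circ\delta_{-1}=(-1)^m\kappa$ and is orthogonal to all polynomials of weighted degree less than $m$. Then $h\in\cG_0$. An operator of weight $w\ge1$ maps $\cG_m$ to $\cG_{m+w}$, because its transpose lowers degrees by $w$. Also $\partial_t$ maps $\cG_m$ to $\cG_{m+2}$, because the moments of degree $m$ are constant in time and those of degree $m+1$ vanish by parity.

We claim that for $F\in\cG_{m+2}$ the equation $(\partial_t-\mathcal L)f=F$ has the solution
\begin{equation}\label{e:duhamel}
f(t)=\int_0^tF(s)*h_{t-s}\,ds\ \in\ \cG_m ,
\end{equation}
where $*$ is convolution on $N_0$. By scaling, it is enough to bound the integrand at $t=1$. For $s\le1/2$ it equals
\[
s^{-(m+2)/2}\int F(1,v)\,h_{1-s}\big((-\delta_\sigma v)*_0\xi\big)\,dv,\qquad\sigma=\sqrt s .
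\]
The $j$-th Taylor coefficient in $\sigma$ of the last factor is a polynomial of degree $j$ in $v$. So the first $m+2$ coefficients integrate to zero, and the integrand satisfies the bounds defining $\cG$ uniformly in $s$. For $s\ge1/2$ the integrand equals
\[
\int F\big(s,\xi*_0(-\delta_{\sqrt{1-s}}\,v)\big)h_1(v)\,dv,
\]
and the same bounds are immediate. Convolution with $h$ preserves the parity and the vanishing moments. This proves the claim.

\begin{proof}[Proof of Lemma~\ref{l:approx}]
Let $b\in\operatorname{Dom}L_0$ and $f\in\cG$. Since $f\circ\Phi$ has zero normal derivative, $b\cdot(f\circ\Phi)$ lies in $\operatorname{Dom}L$. Its image under $L$ is obtained by applying
\[
\mathbb L=L_0-\sum_aT_aX_a-\sum_{a,c}(\omega^a\cdot\omega^c)X_aX_c
\]
to $b\otimes f$ and evaluating at $\xi=\Phi(x)$. Decompose this operator by weight, as a finite sum $\mathbb L=L_0+\mathbb L_1+\mathbb L_2+\cdots$. Then
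\[
\mathbb L_1=-\sum_{a\le k}T_aX_a^0,\qquad
\mathbb L_2=-\sum_{a,c\le k}(\omega^a\cdot\omega^c)X_a^0X_c^0-\sum_aT_aX_a^{(2)},
\]
where $X_a^{(2)}$ is the part of $X_a$ of weight two.

We look for $W_m$ in the algebraic tensor product $\operatorname{Dom}L_0\otimes\cG_m$ satisfying
\begin{equation}\label{e:hier}
L_0W_m+\partial_tW_{m-2}+\sum_{w\ge1}\mathbb L_wW_{m-w}=0,\qquad m\ge0,
\end{equation}
where $W_m=0$ for $m<0$. Write $W_m=\phi_0f_m+W_m^\perp$, with $W_m^\perp\perp\phi_0$. The part of~\eqref{e:hier} orthogonal to $\phi_0$ defines $W_m^\perp$ in terms of $f_0,\dots,f_{m-1}$. It also shows that
\[
W_m^\perp-\sum_{a\le k}g_aX_a^0f_{m-1}
\]
depends only on $f_0,\dots,f_{m-2}$.

Recall that $\ip{T_a\phi_0,\phi_0}=0$ and $\ip{T_ag_c,\phi_0}=-\ip{L_0g_a,g_c}$. So the $\phi_0$-component of~\eqref{e:hier} holds automatically at orders $0$ and $1$. At order $m+2$ it does not involve $f_{m+1}$, and by~\eqref{e:A} it reads
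\[
(\partial_t-\mathcal L)f_m=F_m .
\]
Here $F_m\in\cG_{m+2}$ depends only on $f_0,\dots,f_{m-1}$, and $F_0=0$. We take $f_0=h$, and define the other $f_m$ by~\eqref{e:duhamel}.

Let $K(t)$ have kernel
\[
\phi_0(y)\sum_{m\le2n+1}W_m(t,x,\xi_{x,y}).
\]
This family is admissible of type $1$. Since the $X_a$ are left invariant, the kernel of $(\partial_t+L)K$ has the same form, with finitely many terms from $L^2(M)\otimes\cG_m$, $m\ge2n+2$. By~\eqref{e:dom} its norm is $O(t^{-n-1})$. Duhamel's formula now gives~\eqref{e:approx}.
\end{proof}

\subsection{First Order Accuracy (Proof of Lemma~\ref{l:first}).}\label{s:first}

\begin{proof}[Proof of Lemma~\ref{l:first}]
Let $K_0(s)$ have kernel $\phi_0(x)\phi_0(y)h_s(\xi_{x,y})$. Since $K$ has type $1$, we have $\|K(s)^*-K_0(s)\|\le Cs^{-1/2}$. We claim that for $s\ge1$,
\begin{equation}\label{e:K0}
\|K_0(s)u-u\|\le Cs^{-1/2}\|u\|+Cs^{1/2}Q(u)^{1/2}.
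\end{equation}
By Lemma~\ref{l:disc} we may replace $u$ by $If=\phi_0w$, where $f=Ru$. By~\eqref{e:poisson},
\[
\int h_s(\xi_{x,y})\phi_0(y)^2\,dy=1+O(s^{-1/2}).
\]
So it remains to bound the $L^2$ norm of
\[
\phi_0(x)\int h_s(\xi_{x,y})\phi_0(y)^2\big(w(y)-w(x)\big)\,dy .
\]
The supremum of $|w(y)-w(x)|$ over $x\in\gamma U$ and $y\in\gamma\beta U$ has $\ell^2$ norm in $\gamma$ at most $C(1+|\beta|_{\mathcal S})\cD(f)^{1/2}$. The norm in question is therefore at most
\[
C\cD(f)^{1/2}\sum_{\beta\in\Gamma}s^{-D/2}e^{-c|\beta|_{\mathcal S}^2/s}(1+|\beta|_{\mathcal S})\le Cs^{1/2}Q(u)^{1/2}.
\]
This proves~\eqref{e:K0}.

By the spectral theorem, $\|E_su-u\|^2\le sQ(u)$ and $Q(E_{t-s}v)\le\|v\|^2/(t-s)$. Using~\eqref{e:approx} and taking adjoints, we get
\[
\|E_t-K(t)\|\le\|(E_s-K(s)^*)E_{t-s}\|+Cs^{-1}\le Cs^{-1/2}+C\Big(\frac s{t-s}\Big)^{1/2}.
\]
Take $s=\sqrt t$.
\end{proof}

\section{Proofs of Proposition~\ref{p:general} and Theorem~\ref{t:counter}.}\label{s:pfgeneral}

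Both proofs turn an inequality for quadratic forms into one for heat traces.

\para{Plan of this section.}
Section~\ref{s:traces} sets up the traces and proves Proposition~\ref{p:general}. Section~\ref{s:surface} constructs the surface and proves Theorem~\ref{t:counter} from two lemmas. The first is proved in Section~\ref{s:groups}, and the second in Sections~\ref{s:block} and~\ref{s:critical}.

\subsection{Heat Traces (Proof of Proposition~\ref{p:general}).}\label{s:traces}
Let $\Delta_G\ge0$ be the operator of the form $\cD$, and let $P_\eta$ be its spectral projection on $[0,\eta]$. Thus
\begin{equation}\label{e:split}
\|f\|^2\le\|P_\eta f\|^2+\eta^{-1}\cD(f).
\end{equation}
Let $\sigma_G$ be the spectral measure of $\Delta_G$ at $\one_e$, and let $\cN_G(\eta)=\sigma_G([0,\eta])=\|P_\eta\one_e\|^2$. We use two classical facts.
\begin{itemize}
\item $G$ is amenable if and only if $\cN_G(\eta)>0$ for all $\eta>0$ (Kesten~\cite{Ke}).
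\item If $G$ does not have polynomial growth, then $\int e^{-t\lambda}d\sigma_G(\lambda)=O(t^{-a})$ for every $a$ (Gromov and Varopoulos, see~\cite[Chapter~VI]{VSC}). Hence $\cN_G(\eta)=O(\eta^a)$ for every $a$.
\end{itemize}

What follows applies whenever $L$ is $-\Delta$ minus a constant and $L\ge0$. As before, $Q$ is its form, $p_t$ is the kernel of $E_t=e^{-tL}$, and $U$ is a bounded fundamental domain. The trace $Z(t)=\int_Up_t(z,z)\,dz$ is the Laplace transform of a positive measure whose support is the spectrum of $L$. So $Z$ is log-convex, and $-Z'/Z$ tends to the bottom of the spectrum. Put $u_z=p_{t/2}(z,\cdot)$. For bounded periodic $\rho$ and for $\zeta\in L^2(\hat M)$, invariance under $G$ gives
\begin{equation}\label{e:unfold}
\begin{gathered}
\int_U\ip{\rho u_z,u_z}\,dz=\int_U\rho(z)p_t(z,z)\,dz,\qquad\int_UQ(u_z)\,dz=-Z'(t),\\
\int_U\sum_{\gamma\in G}|\ip{u_z,\gamma\zeta}|^2\,dz=\|E_{t/2}\zeta\|^2\le\|\zeta\|^2 .
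\end{gathered}
\end{equation}
For $t\ge1$ and $x,y$ in a compact subset of the interior, the parabolic Harnack inequality gives
\begin{equation}\label{e:harnack}
p_t(x,x)\le Cp_{t+2}(y,y)\le Cp_t(y,y).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:general}]
(1) By Lemma~\ref{l:disc} and~\eqref{e:split}, for $\eta\le1$ we have
\[
\|u\|^2\le C\|P_\eta Ru\|^2+C\eta^{-1}Q(u).
\]
Here $\|P_\eta Ru\|^2=\sum_\gamma|\ip{u,\gamma\zeta}|^2$ with $\zeta=R^*P_\eta\one_e$. So~\eqref{e:unfold} gives $Z\le C\cN_G(\eta)-C\eta^{-1}Z'$. Taking $\eta=t^{-1/2}$ and using Gronwall's lemma, we get $Z(t)=O(t^{-a})$ for every $a$. By~\eqref{e:harnack} and Cauchy--Schwarz, $p_t(x,y)\le C_{x,y}Z(t)$.

(2) Testing $Q(If)\le C\cD(f)$ with F\o lner sets shows that the spectrum of $L$ starts at $0$. Hence $-Z'=o(Z)$. Let
\[
\zeta_0=R^*\one_e,\qquad\zeta_x=p_1(x,\cdot)/\phi_0(x),\qquad\zeta=\zeta_x-\zeta_0 .
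\]
Then $\zeta$ has Gaussian decay and $\int\zeta\phi_0=0$. It follows that $\ip{If,\gamma\zeta}=\sum_\beta c_\beta f(\gamma\beta)$, with $\sum c_\beta=0$ and $\sum|c_\beta||\beta|_{\mathcal S}<\infty$. The map $u\mapsto(\ip{u,\gamma\zeta})_\gamma$ is bounded from $L^2$ to $\ell^2$. So Lemma~\ref{l:disc} gives $\sum_\gamma|\ip{u,\gamma\zeta}|^2\le C_xQ(u)$, and~\eqref{e:unfold} gives
\[
\|E_{t/2}(\zeta_x-\zeta_0)\|^2=o(Z).
\]
In the same way, $\|u\|^2\le C\|Ru\|^2+CQ(u)$ gives $Z\le C\|E_{t/2}\zeta_0\|^2+o(Z)$. Therefore
\[
\frac{p_{t+2}(x,y)}{\phi_0(x)\phi_0(y)}=\ip{E_{t/2}\zeta_x,E_{t/2}\zeta_y}\sim\|E_{t/2}\zeta_0\|^2 .\qedhere
\]
\end{proof}

\subsection{The Counterexample (Proof of Theorem~\ref{t:counter}).}\label{s:surface}

\begin{lemma}[Oscillating groups]\label{l:groups}
There are amenable groups $G_1,G_2$, each given with two generators, such that $\int\lambda^{-2}d\sigma_{G_i}(\lambda)<\infty$ and the following holds. For every $n\ge1$ and each ordering $\{i,j\}=\{1,2\}$, there is $\eta\in(0,1/n)$ with
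\[
\cN_{G_j}(n\eta)<\cN_{G_i}(\eta)^n .
\]
\end{lemma}

Let $Y$ be a compact orientable surface of genus two with one boundary circle $S=\R/2\pi\Z$. Give it a metric that is a product near $S$. Let $M$ consist of two mirror copies of $Y$, joined by the flat \emph{neck} $S\times[0,\ell]$. The length $\ell$ will be large. From now on $C$, $c$ and $O(\cdot)$ are independent of $\ell$, while $C_\ell$ may depend on it.

Cut $Y$ along two disjoint interior simple closed curves, chosen so that the result $Y'$ is connected. Let $\beta_1,\beta_2$ be the generators of $G_i$. Take \emph{cells} $\{\gamma\}\times Y'$ for $\gamma\in G_i$, and glue one side of the $r$-th cut in cell $\gamma$ to the other side of it in cell $\gamma\beta_r$. This gives a $G_i$-cover $Y_i$ of $Y$, with boundary circles $S_\gamma$.

Now let $G=G_1*G_2$. Apply the same gluing to copies of the cut surface $M$ indexed by $G$, using the generators of $G_i$ on the $i$-th copy of $Y$. This gives a $G$-cover $\hat M$. It consists of \emph{blocks} of types $1$ and $2$, which are copies of $Y_1$ and $Y_2$. Each boundary circle of a block is joined by a neck to a block of the other type. The incidence graph is the Bass--Serre tree of the free product. We write $u_B$ for the restriction of $u$ to a block $B$.

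Fix a smooth $\rho\ge0$, supported in the interior of $Y'$, with $\int\rho=1$. Let $\rho_i$ be this function on the $i$-th copy of $Y$, extended by zero to $M$, and put $\|u\|_i^2=\int_{\hat M}\rho_iu^2$. For the rest of the paper, $R\colon L^2(Y_i)\to\ell^2(G_i)$ denotes the map
\[
Rw(\gamma)=\int_{\{\gamma\}\times Y'}\rho w .
\]

\begin{lemma}[A doubly critical potential]\label{l:critical}
For all large $\ell$ there is a smooth $V>0$ on $M$ such that the form $Q(u)=\int_{\hat M}(|\nabla u|^2-Vu^2)$ is nonnegative on $H^1(\hat M)$, and the following holds for each ordering $\{i,j\}=\{1,2\}$.
\begin{enumerate}
\item For $0<\eta\le1$,
\begin{equation}\label{e:key}
\|u\|_j^2\le C\sum_{B\text{ of type }j}\|P_\eta Ru_B\|^2+C\eta^{-1}Q(u)+C\ell^{-2}\|u\|_i^2 .
\end{equation}
\item Let $B_0$ be the block of type $i$ stabilized by $G_i$. There is a bounded $G_i$-equivariant map $J\colon\ell^2(G_i)\to H^1(\hat M)$ with
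\[
R(Jf)_{B_0}=f,\qquad Q(Jf)\le C\cD(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Multiply the metric by $V$. In two dimensions this leaves the Dirichlet integral unchanged. So, on $L^2(V\,dx)$, the form $Q$ defines the operator $L=-\Delta-1\ge0$, where $\Delta$ is the Laplacian of the new metric. Thus $p_t=e^t\hat H(t,\cdot,\cdot)$. Put
\[
m_i(t)=\int_M\rho_i(x)\,p_t(x,x)\,dx ,
\]
where $dx$ is the old area element. By~\eqref{e:harnack}, $Z\le C_\ell m_i$. Write $\cN_i=\cN_{G_i}$.

\emph{Step 1: an upper bound.} The group $G$ permutes the cells of type $j$ simply transitively. So the sum in~\eqref{e:key} equals $\sum_{\gamma\in G}|\ip{u,\gamma\zeta}|^2$, where $\zeta=R^*P_\eta\one_e$ is supported in one block and $\|\zeta\|^2\le C_\ell\cN_j(\eta)$. By~\eqref{e:unfold},
\begin{equation}\label{e:upper}
m_j(t)\le C_\ell\,\cN_j(\eta)-C\eta^{-1}Z'(t)+C\ell^{-2}m_i(t).
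\end{equation}

\emph{Step 2: a lower bound.} Regard $R$ as acting on $L^2(\hat M)$ by restriction to $B_0$, so that $RJ=1$. Let $\Pi$ be the spectral projection of $L$ on $[0,b\eta]$. For $f$ in the range of $P_\eta$,
\[
\|R(1-\Pi)Jf\|\le C_\ell(b\eta)^{-1/2}Q(Jf)^{1/2}\le C_\ell b^{-1/2}\|f\| .
\]
Choose $b=b(\ell)$ so that the right side is at most $\|f\|/2$. Then $T=R\Pi JP_\eta$ satisfies $\|T\one_e\|\ge\frac12\|P_\eta\one_e\|$. Since $T$ commutes with left translations of $G_i$,
\[
\|T\one_e\|=\|T^*\one_e\|\le C_\ell\|\Pi R^*\one_e\|.
\]
Choose $U$ to contain the cell that supports $R^*\one_e$. Then
\[
\|\Pi R^*\one_e\|^2\le C_\ell\operatorname{Tr}(\one_U\Pi\one_U)\le C_\ell e^{b\eta t}Z(t).
\]
We conclude that for all $t,\eta>0$,
\begin{equation}\label{e:lower}
Z(t)\ge C_\ell^{-1}e^{-b\eta t}\,\cN_i(\eta).
\end{equation}

\emph{Step 3: the choice of times.} Given $n$, take $\eta$ from Lemma~\ref{l:groups}. Write $\cN_i(\eta)=e^{-\alpha}$ and let $t_n=\alpha/\eta$. Both $\alpha$ and $t_n$ tend to infinity with $n$, since $\sigma_{G_i}$ has no atom at $0$. By~\eqref{e:lower}, $Z(t_n)\ge C_\ell^{-1}e^{-(b+1)\alpha}$. For large $n$, log-convexity then gives
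\[
-\frac{Z'(t_n)}{Z(t_n)}\le\frac{\log Z(1)-\log Z(t_n)}{t_n-1}\le C_\ell\,\eta .
\]
Apply~\eqref{e:upper} with $n\eta$ in place of $\eta$. Since $\cN_j(n\eta)<e^{-n\alpha}$ and $Z\le C_\ell m_i$, we obtain
\[
\frac{m_j(t_n)}{m_i(t_n)}\le C_\ell e^{-(n-b-1)\alpha}+\frac{C_\ell}n+C\ell^{-2}.
\]
Fix $\ell$ so large that $C\ell^{-2}\le1/2$. Using both orderings of $\{1,2\}$, we find
\[
\liminf_{t\to\infty}\frac{m_1}{m_2}\le\frac12,\qquad\limsup_{t\to\infty}\frac{m_1}{m_2}\ge2 .
\]
Now fix $y$, and suppose that $p_t(x,x)/p_t(y,y)$ converges for every $x$. By~\eqref{e:harnack} this ratio is bounded above and below on $U$. Dominated convergence would then force $m_1/m_2$ to converge. So the ratio fails to converge for some $x$.
\end{proof}

\subsection{Oscillating Groups (Proof of Lemma~\ref{l:groups}).}\label{s:groups}

\begin{proof}[Proof of Lemma~\ref{l:groups}]
A marked group is a quotient of the free group $F_2=\ip{a,b}$. Marked groups form a compact metrizable space under pointwise convergence of their kernels. Each moment of $\sigma_G$ depends only on a finite ball in the Cayley graph, so $G\mapsto\sigma_G$ is weakly continuous. Let $G\otimes G'$ be the quotient of $F_2$ by the intersection of the two kernels. It embeds in $G\times G'$, and depends continuously on $G$ and $G'$.

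Let $W=(\Z/2)\wr\Z$ be the lamplighter group. Let $\mathcal X$ be the closure of the set of groups $W\otimes F$ with $F$ finite. These groups are amenable, so amenable groups are dense in $\mathcal X$.

Non-amenable groups are dense in $\mathcal X$ as well. Indeed, the groups
\[
W_n=\ip{a,b\mid a^2,\ [a,b^rab^{-r}]\text{ for }1\le r\le n}
\]
map onto $W$ and converge to it. Each is an HNN extension of a finite group, hence virtually free, and it is not virtually cyclic. So $W_n\otimes F$ is non-amenable and residually finite, and it converges to $W\otimes F$. Being residually finite, $W_n\otimes F$ is a limit of finite marked groups $F^{(r)}$. Then
\[
W\otimes F^{(r)}\to W\otimes W_n\otimes F=W_n\otimes F,
\]
so $W_n\otimes F\in\mathcal X$.

Every $G\in\mathcal X$ maps onto $W$, so its return probability is at most that of $W$. The latter is $O(t^{-3})$, since $W$ has exponential growth. Therefore
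\[
\int\lambda^{-2}d\sigma_G=\int_0^\infty t\int e^{-t\lambda}d\sigma_G(\lambda)\,dt<\infty .
\]

For given $n,i,j$, consider the pairs $(G_1,G_2)\in\mathcal X^2$ for which some $\eta\in(0,1/n)$ satisfies
\[
\sigma_{G_j}([0,n\eta])<\sigma_{G_i}([0,\eta))^n .
\]
This set is open, by weak continuity. By Kesten's criterion it contains every pair with $G_i$ amenable and $G_j$ non-amenable, so it is dense. Baire's theorem gives a pair that lies in all these sets. Both of its members are amenable, again by Kesten's criterion.
\end{proof}

\subsection{Estimates on a Single Block.}\label{s:block}
The group $G$ is non-amenable. By Brooks' theorem~\cite{Br}, the spectrum of $-\Delta$ on $\hat M$, in the original metric, is therefore bounded away from $0$. Let $\nu>0$ be the smaller of $\ell^{-3}$ and the bottom of this spectrum. For an operator $\Lambda$ on $L^2(S)$ we write $\Lambda[f]=\ip{\Lambda f,f}$.

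By separation of variables, the minimum of $\int(|\nabla u|^2-\nu u^2)$ on a neck with boundary values $f,f'$ is
\begin{equation}\label{e:neck}
\Lambda[f]+\Lambda[f']-2\ip{\Lambda'f,f'} .
\end{equation}
Here $\Lambda$ and $\Lambda'$ multiply the $n$-th Fourier mode by $q_n\coth(\ell q_n)$ and $q_n/\sinh(\ell q_n)$, where $q_n^2=n^2-\nu$. The multiplier of $\Lambda$ is $\ell^{-1}+O(\ell^{-2})$ at $n=0$, and lies in $[0,2|n|]$ for $n\ne0$. Also $\|\Lambda'\|\le2/\ell$.

\begin{lemma}\label{l:block}
Let $\ell$ be large and $0\le s\le7/\ell$. Let $\Sigma$ be an operator on $L^2(S)$ with $0\le\Sigma\le1/\ell$. Suppose that the form
\begin{equation}\label{e:E}
\cE(w)=\int_{Y_i}\big(|\nabla w|^2-(\nu+s\rho)w^2\big)+\sum_{\gamma\in G_i}(\Lambda-\Sigma)[w|_{S_\gamma}]
\end{equation}
is nonnegative on $H^1(Y_i)$. Then there is a number
\begin{equation}\label{e:mu}
\mu=2\pi/\ell-s-\Sigma[1]+O(\ell^{-2}),\qquad\mu\ge0,
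\end{equation}
with the following properties.
\begin{enumerate}
\item We have $\mu\|Rw\|^2+c\cD(Rw)\le\cE(w)$ and $\|w\|_{H^1}^2\le C\|Rw\|^2+C\cE(w)$.
\item There is a bounded equivariant map $\tilde I\colon\ell^2(G_i)\to H^1(Y_i)$ with $R\tilde I=1$ and $\cE(\tilde If)\le\mu\|f\|^2+C\cD(f)$.
\item There is a linear map $\mathsf G\colon L^2(S)\to H^1(Y_i)$ of norm at most $C$ such that $\cE(\mathsf Gf,w)=\ip{f,w|_{S_e}}$ for all $w$. In particular, $\|w|_{S_e}\|_{L^2}^2\le C\cE(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak e$ be the contribution of one cell to~\eqref{e:E}. It is a form on $H^1(Y')\supset H^1(Y)$. Up to a form of norm $O(1/\ell)$, it equals $\int|\nabla w|^2$ plus the nonzero modes of $\Lambda$. The latter form has the constants as its kernel, and is comparable to $\|w\|_{H^1}^2$ on the subspace $\int\rho w=0$.

Hence $\mathfrak e$ has a minimizer $\psi$ on $\{w\in H^1(Y):\int\rho w=1\}$, and $\|\psi-1\|_{H^1}=O(1/\ell)$. The minimum $\mu$ equals $\mathfrak e(1)+O(\ell^{-2})$, which is the formula in~\eqref{e:mu}. Moreover, $\mathfrak e(\psi,w)=\mu\int\rho w$ for $w\in H^1(Y)$. Near the cuts $-\Delta\psi=\nu\psi$, so $\psi-1$ is $O(1/\ell)$ in $C^1$ there. Define
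\[
\mathfrak e'(w)=\mathfrak e(w)-\int_{\partial Y'\setminus S}\frac{\partial_{\mathbf n}\psi}{\psi}\,w^2 ,
\]
where $\mathbf n$ is the outward normal. By Green's formula, $\mathfrak e'(\psi,w)=\mu\int\rho w$ for all $w\in H^1(Y')$. The added term has norm $O(1/\ell)$, and it cancels between adjacent cells.

Let $w_\gamma$ be the restriction of $w\in H^1(Y_i)$ to cell $\gamma$, and let $w_\gamma^\circ=w_\gamma-Rw(\gamma)\psi$. We have shown that
\begin{equation}\label{e:cells}
\cE(w)=\mu\|Rw\|^2+\sum_\gamma\mathfrak e'(w^\circ_\gamma),\qquad\mathfrak e'(w_\gamma^\circ)\asymp\|w_\gamma^\circ\|_{H^1(Y')}^2 .
\end{equation}

Let $(\chi_\gamma)$ be an equivariant smooth partition of unity, with $\chi_\gamma=1$ on cell $\gamma$ outside a small neighborhood of the cuts. Put $\tilde If=\psi\sum f(\gamma)\chi_\gamma$. Then~(2) follows from~\eqref{e:cells}. Since $\cE\ge0$ and $G_i$ is amenable, (2) forces $\mu\ge0$.

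On the cut shared by cells $\gamma$ and $\gamma\beta_r$, we have
\[
\big(Rw(\gamma)-Rw(\gamma\beta_r)\big)\psi=w^\circ_{\gamma\beta_r}-w^\circ_\gamma .
\]
The trace theorem gives $\cD(Rw)\le C\sum\|w_\gamma^\circ\|_{H^1}^2$, and~(1) follows.

For~(3), let $0<\eps\le1$. Give $H^1(Y_i)$ the equivalent inner product $\cE_\eps=\cE+\eps\|R\cdot\|^2$, and take adjoints with respect to it. Put
\[
\mathsf a=(\Delta_{G_i}+\eps)^{-1/2},\qquad R_fw(\gamma)=\ip{f,w|_{S_\gamma}}.
\]
By~(1), $\|\mathsf a^{-1}R\|\le C$. By~\eqref{e:cells}, $R_fw$ differs from $\ip{f,\psi|_S}Rw$ by at most $C\|f\|\cE(w)^{1/2}$ in $\ell^2$. Hence $\|\mathsf a^{-1}R_f\|\le C\|f\|$.

The function $v_\eps=R_f^*\one_e$ solves $\cE_\eps(v_\eps,w)=\ip{f,w|_{S_e}}$. It satisfies
\[
\cE_\eps(v_\eps)\le C\|f\|^2\|\mathsf a\one_e\|^2\le C\|f\|^2 .
\]
Also $Rv_\eps=\mathsf aT\mathsf a\one_e$, where $T=(\mathsf a^{-1}R)(\mathsf a^{-1}R_f)^*$ commutes with left translations and has norm at most $C\|f\|$. On the algebra of such operators, $\tau(T)=\ip{T\one_e,\one_e}$ is a trace. By Cauchy--Schwarz and Lemma~\ref{l:groups},
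\[
\|Rv_\eps\|^2=\tau(\mathsf a^2T^*\mathsf a^2T)\le\|T\|^2\tau(\mathsf a^4)\le C\|f\|^2\int\lambda^{-2}d\sigma_{G_i}\le C\|f\|^2 .
\]
By~(1), $\|v_\eps\|_{H^1}\le C\|f\|$, and a weak limit as $\eps\to0$ solves the equation in~(3). The solution is unique, and hence linear in $f$. Indeed, $\cE(v)=0$ makes $Rv\in\ell^2$ constant, so $Rv=0$ and then $v=0$. The last assertion follows from Cauchy--Schwarz for $\cE$.
\end{proof}

\subsection{The Critical Potential (Proof of Lemma~\ref{l:critical}).}\label{s:critical}

\begin{proof}[Proof of Lemma~\ref{l:critical}]
Consider the potentials $V=\nu+s_1\rho_1+s_2\rho_2$. Let $\Omega$ be the set of $(s_1,s_2)\in[0,7/\ell]^2$ for which $Q\ge0$. It is compact, and it contains $(0,0)$ by the choice of $\nu$. We choose a point of $\Omega$ that maximizes $s_1+s_2$.

\emph{Step 1: eliminating the branches.} A \emph{branch} is a component of the complement of a block. Take a branch attached to a block of type $i$. Consider compactly supported $H^1$ functions on it that have trace $f$ on the attaching circle and vanish on all blocks beyond the first $n$ generations. Define $\Sigma_i^n$ by letting $\Lambda[f]-\Sigma_i^n[f]$ be the infimum of $\int(|\nabla u|^2-Vu^2)$ over these functions. By~\eqref{e:neck}, $\Sigma_i^0=0$.

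We show by induction that $\Sigma_i^n$ is a bounded quadratic form on $L^2(S)$, with $0\le\Sigma_i^n\le C\ell^{-2}$ and $C$ independent of $n$. Assume this for $n$. Let $\cE_j^n$ be the form~\eqref{e:E} on $Y_j$ with $s=s_j$ and $\Sigma=\Sigma_j^n$. Extend a compactly supported function on a block into the branches, almost optimally, and use $Q\ge0$. This shows that $\cE_j^n\ge0$, so Lemma~\ref{l:block} applies.

Identify the first block of the branch with $Y_j$, so that $S_e$ faces the attaching circle. Minimizing over the first neck and over the sub-branches gives
\begin{equation}\label{e:recursion}
\Sigma_i^{n+1}[f]=\sup_w\Big(2\ip{\Lambda'f,w|_{S_e}}-\cE_j^n(w)-\Sigma_j^n[w|_{S_e}]\Big).
\end{equation}
By Lemma~\ref{l:block}(3), this is a quadratic form lying between $0$ and $C\|\Lambda'f\|^2\le C\ell^{-2}\|f\|^2$. The constant here requires only that $\Sigma_j^n\le1/\ell$. So the induction closes for large $\ell$.

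The forms $\Sigma_i^n$ increase to a limit $\Sigma_i\le C\ell^{-2}$, which corresponds to the infimum with no restriction on the generations. The same arguments show that the corresponding forms $\cE_i$ are nonnegative, and that~\eqref{e:recursion} holds without superscripts. Let $\mu_i$, $\tilde I_i$ and $\mathsf G_i$ be given by Lemma~\ref{l:block}.

Put $\cF_j(w)=\cE_j(w)+\Sigma_j[w|_{S_e}]$, and let $\mathsf t$ denote the trace on $S_e$. The supremum in~\eqref{e:recursion} is attained at
\[
\mathsf h_jf=\mathsf G_j(1+\Sigma_j\mathsf t\,\mathsf G_j)^{-1}\Lambda'f,\qquad\|\mathsf h_jf\|_{H^1}\le C\ell^{-1}\|f\|_{L^2} .
\]
Completing the square gives
\begin{equation}\label{e:square}
\cF_j(w)-2\ip{\Lambda'f,w|_{S_e}}+\Sigma_i[f]=\cF_j(w-\mathsf h_jf).
\end{equation}

\emph{Step 2: a sum of squares.} Root the tree at a block $B_0$. Identify every other block $B$ with $Y_1$ or $Y_2$ so that $S_e$ faces the root. For $u\in H^1(\hat M)$, let $f_B$ be the trace of $u$ at the far end of the neck attached to this circle. Put $f_{B_0}=0$. We omit the subscripts of $\cE,\cF,\mathsf h$ when they are determined by the block. Bounding the energy of each neck from below by~\eqref{e:neck}, and summing~\eqref{e:square} over the blocks, we get
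\begin{equation}\label{e:sos}
Q(u)\ge\cE(u_{B_0})+\sum_{B\ne B_0}\cF(u_B-\mathsf hf_B)\ge\sum_B\cE(u_B-\mathsf hf_B).
\end{equation}
The first inequality is an equality if $u$ minimizes the energy on each neck. All the sums converge absolutely.

\emph{Step 3: proof of~(1).} Let $n_j=\sum\|u_B\|_{H^1}^2$, summed over the blocks of type $j$. For such blocks, the $f_B$ with $B\ne B_0$ are traces on distinct boundary circles of blocks of type $i$. Hence
\[
\sum_{B\text{ of type }j}\|\mathsf hf_B\|_{H^1}^2\le C\ell^{-2}n_i .
\]
Apply Lemma~\ref{l:block}(1) and~\eqref{e:split} to $w=u_B-\mathsf hf_B$, and sum using~\eqref{e:sos}. This gives
\[
n_j\le C\sum_{B\text{ of type }j}\|P_\eta Ru_B\|^2+C\eta^{-1}Q(u)+C\ell^{-2}n_i .
\]
The same argument for type $i$, without~\eqref{e:split}, gives
\[
n_i\le C\|u\|_i^2+CQ(u)+C\ell^{-2}n_j .
\]
Since $\|u\|_j^2\le Cn_j$, these two bounds imply~\eqref{e:key} for large $\ell$.

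If $\mu_j>0$, we may use $\|Rw\|^2\le\cE_j(w)/\mu_j$ in place of~\eqref{e:split}. In that case we obtain, for some finite $C'$,
\begin{equation}\label{e:gap}
\|u\|_j^2\le C'Q(u)+\tfrac12\|u\|_i^2 .
\end{equation}

\emph{Step 4: both types are critical.} By~\eqref{e:mu}, $s_1$ and $s_2$ are strictly less than $7/\ell$. Suppose that $\mu_j>0$.

If $s_i>0$, then~\eqref{e:gap} shows that for small $\eps$ we can raise $s_j$ by $\eps$ and lower $s_i$ by $\eps/2$ while staying in $\Omega$. If $s_i=0$, then $\mu_i>0$ by~\eqref{e:mu}. Adding the two versions of~\eqref{e:gap} then shows that both $s_1$ and $s_2$ can be raised. Either case contradicts maximality. Hence $\mu_1=\mu_2=0$.

\emph{Step 5: proof of~(2).} Given $f\in\ell^2(G_i)$, define $u=Jf$ as follows. Set $u_{B_0}=\tilde I_if$, then set $u_B=\mathsf hf_B$ generation by generation, and use the minimizer on each neck. The sum of $\|u_B\|_{H^1}^2$ over a generation is at most $C\ell^{-2}$ times the sum over the previous one. So $J$ is bounded into $H^1(\hat M)$. It is equivariant, and $R(Jf)_{B_0}=f$. By the equality case of~\eqref{e:sos}, Lemma~\ref{l:block}(2) and $\mu_i=0$,
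\[
Q(Jf)=\cE_i(\tilde I_if)\le C\cD(f).\qedhere
\]
\end{proof}

\end{document}
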